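\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BB}{\mathrm{B}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\Kn}{\mathrm{K}(n)}
\newcommand{\Tn}{\mathrm{T}(n)}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SpKn}{\Sp_{\Kn}}
\newcommand{\SpTn}{\Sp_{\Tn}}
\newcommand{\cMod}{\widehat{\mathrm{Mod}}}
\newcommand{\Nm}{\mathrm{Nm}}
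\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\too}{\longrightarrow}
\newcommand{\qin}{\quad\in\quad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\title{Chromatic higher semiadditivity via symmetric powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We deduce the $\infty$-semiadditivity of $\Kn$-local spectra from Tate vanishing for finite groups by a short argument, which uses neither the Ravenel--Wilson computation nor algebraic K-theory.
An elementary fact about Hopf algebras in characteristic zero shows that a $\pi$-finite loop space with dualizable Morava E-homology has positive Euler characteristic.
One of its symmetric powers then has Euler characteristic prime to $p$, and this forces the norm map of its delooping to be invertible.
The argument applies to $\Tn$-local spectra as well.
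\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Background}

A theorem of Hopkins--Lurie \cite{HL} asserts that the category\footnote{We write ``category'' for ``$\infty$-category''.} $\SpKn$ is $\infty$-semiadditive.
That is, for every $\pi$-finite space $B$ and every $X\colon B \to \SpKn$, a canonical norm map
\[
	\Nm\colon \colim_B X \too \lim_B X \qin \SpKn
\]
is invertible.
When $B$ is the classifying space of a finite group, this is the older Tate vanishing theorem of Greenlees--Sadofsky and Hovey--Sadofsky \cite{GS,HSa}, of which Clausen--Mathew \cite{CM} have given a short proof.

The earlier proofs of the general case all rest on a major additional input.
Hopkins--Lurie use the Ravenel--Wilson computation \cite{RW} of $\Kn_*(\BB^m C_p)$, lift it to Morava E-theory, and analyze it with Dieudonn\'e theory.
Carmeli--Schlank--Yanovski \cite{CSY}, who also treat $\SpTn$, start from Tate vanishing and induct on the truncation level of $B$.
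Using a power operation on cardinalities of $\pi$-finite spaces, they reduce the theorem to the non-vanishing of the Morava--Euler characteristic of $\BB^m C_p$, which they read off from \cite{RW}.
Ben-Moshe--Carmeli--Schlank--Yanovski \cite{card} obtain this non-vanishing instead from higher descent for algebraic K-theory, redshift and the chromatic nullstellensatz.
Finally, Ben-Moshe \cite{BM} argues by induction on the height, using descent, purity and redshift for algebraic K-theory.

\subsection*{Overview}

The purpose of this paper is to replace these inputs by two pieces of elementary algebra.

\begin{theorem}[Theorem \ref{main}]\label{main-intro}
	For every prime $p$ and every height $n \geq 0$, the category $\SpKn$ is $\infty$-semiadditive.
\end{theorem}

Write $\one[G]$ for the $\Kn$-local suspension spectrum of a space $G$, and $\Sym^k X := (X^{\otimes k})_{h\Sigma_k}$.
For $n \geq 1$, a dualizable $\Kn$-local spectrum $X$ has an Euler characteristic $\chi(X) \in \ZZ$, the difference of the ranks of its even and odd Morava E-homology.
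The theorem is a formal consequence of the following.

\begin{theorem}[Propositions \ref{positive} and \ref{sylow}]\label{key-intro}
	Let $n \geq 1$, and let $G$ be a $\pi$-finite loop space such that $\one[G]$ is dualizable.
	\begin{enumerate}
		\item The integer $\chi(\one[G])$ is positive.
		\item If $N$ is the largest power of $p$ dividing it, then $\chi(\Sym^N \one[G])$ is prime to $p$.
	\end{enumerate}
\end{theorem}

For the first part, we extend scalars from Morava E-theory to a field of characteristic zero.
The cohomology of $G$ becomes a finite-dimensional Hopf superalgebra on which some power map is trivial, and such an algebra has no odd part.
For the second part, the generating series of the numbers $\chi(\Sym^k X)$ is the $\chi(X)$-th power of a series $1 + t + \cdots$ with integer coefficients, and we reduce it modulo $p$.

To deduce Theorem \ref{main-intro}, suppose that $\SpKn$ is $m$-semiadditive, and let $B$ be a connected $(m{+}1)$-finite space.
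The inductive hypothesis makes $\one[\Omega B]$ dualizable, so Theorem \ref{key-intro} applies to it.
This object underlies a local system $V$ on $B$, the regular representation.
The norm is formally invertible on all tensor multiples of $V$, and hence, by Tate vanishing, on those of $W = \Sym^N V$.
Since the dimension of $W$ is invertible, every local system is a retract of a tensor multiple of $W$, and we are done.

Like \cite{CSY} and \cite{BM}, we take Tate vanishing for finite groups as known.
Beyond it and the formal properties of norm maps, the proof of Theorem \ref{main-intro} uses only that Morava E-theory is a commutative ring spectrum whose dualizable $\Kn$-local modules are perfect.
We never compute the homology, or even the Euler characteristic, of a space.
All connected $B$ are treated at once, so there is no reduction to $p$-spaces or to Eilenberg--MacLane spaces.
We also need no calculus of cardinalities, and no thick subcategory argument to descend from E-theory to the sphere.
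With one application of the nilpotence theorem, the same proof recovers the $\infty$-semiadditivity of $\SpTn$ (Theorem \ref{telescopic}).

The closest earlier argument is that of \cite{CSY}.
The induction on $m$, the role of a non-zero Euler characteristic, and the idea of removing factors of $p$ by extended powers are all due to them.
Part (2) of Theorem \ref{key-intro} is a one-step substitute for their iterated power operation.
Our main contribution is the observation that the non-vanishing in part (1) follows directly from dualizability, which the induction provides for free.
The algebra involved is classical.
Part (1) adapts the usual proof that a finite group scheme killed by an invertible integer is \'etale.
The generating series is an analogue of Macdonald's formula \cite{Mac}, chromatic versions of which appear in work of Tamanoi and Ganter \cite{Tam,Gan}, and the congruence is the one behind Wielandt's proof of Sylow's theorem \cite{Wie}.
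Splitting the unit off $W \otimes W^\vee$ is familiar from modular representation theory \cite{BC}, and testing invertibility at a base point is also a step in \cite{CM}.

The proof leaves the following open.

\begin{question}
	Can the passage to Morava E-theory be avoided?
\end{question}

\begin{remark}
	It is conjectured in \cite{CSY} that every presentable stable $1$-semiadditive category is $\infty$-semiadditive.
	Our argument does not prove this, since both parts of Theorem \ref{key-intro} rely on the finiteness of dualizable modules over Morava E-theory.
\end{remark}

\section{Norm maps}\label{sec-norms}

This section fixes notation and collects what we need about higher semiadditivity.
Fix a prime $p$ and a height $n \geq 1$ (for the easy case $n=0$, see the proof of Theorem \ref{main}).
Let $\CC := \SpKn$, with unit $\one$.
Let $E$ be a Morava E-theory of height $n$, which is a commutative algebra in $\CC$ by \cite{GH}.
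It is even and $2$-periodic, and $\pi_0 E$ is a regular local domain of characteristic zero and residue characteristic $p$.
We write $\cMod_E$ for the category of $E$-modules in $\CC$.
Tensor products and colimits are always formed in these localized categories, and $X[A]$ denotes the colimit of the constant diagram on $X$ indexed by a space $A$.

A space is \emph{$m$-finite} if it is $m$-truncated and has finitely many components and finite homotopy groups.
It is \emph{$\pi$-finite} if it is $m$-finite for some $m$.
For a map of spaces $f\colon A \to B$, we denote by $f_!$ and $f_*$ the left and right adjoints of $f^*\colon \CC^B \to \CC^A$.
We use the following formal facts from \cite[\S4]{HL}.
Suppose that $\CC$ is $m$-semiadditive, where $m \geq 0$.
\begin{enumerate}
	\item[(N1)] Every map $f$ with $(m{+}1)$-finite fibers has a norm $\Nm_f\colon f_! \to f_*$, which is invertible if the fibers are $m$-finite.
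	\item[(N2)] The category $\CC$ is $(m{+}1)$-semiadditive if and only if the norm of $B \to \pt$ is invertible for every $(m{+}1)$-finite $B$. It suffices to consider connected $B$, as the norm of a finite disjoint union is the direct sum of the norms.
	\item[(N3)] For composable maps $f$ and $g$ as in (N1), the norm $\Nm_{gf}$ is the composite $g_! f_! \to g_* f_! \to g_* f_*$ of the maps induced by $\Nm_g$ and $\Nm_f$ \cite[Remark 4.2.4]{HL}.
\end{enumerate}
By definition, $\infty$-semiadditive means $m$-semiadditive for all $m$.
The base of our induction is Tate vanishing.

\begin{thm}[\cite{GS,HSa}, see also \cite{CM}]\label{tate}
	For every finite group $\Gamma$ acting on $X \in \CC$, the norm $X_{h\Gamma} \to X^{h\Gamma}$ is an isomorphism.
	In other words, $\CC$ is $1$-semiadditive.
\end{thm}

We record two standard consequences of $m$-semiadditivity.

\begin{lem}\label{formal}
	Suppose that $\CC$ is $m$-semiadditive, and let $A$ be an $m$-finite space.
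	\begin{enumerate}
		\item For every space $B$, the functor $\lim_B\colon \CC^B \to \CC$ preserves $A$-shaped colimits.
		\item In both $\CC$ and $\cMod_E$, dualizable objects are closed under $A$-shaped colimits.
	\end{enumerate}
\end{lem}

\begin{proof}
	The functors $\colim_A, \lim_A\colon \CC^A \to \CC$ are isomorphic, so each preserves all limits and all colimits.
	In particular, the interchange map $\colim_A \lim_B \to \lim_B \colim_A$ is invertible, which is (1).

	For (2), let $\DD$ be either category.
	Limits and colimits of modules are computed in $\CC$, so $\lim_A\colon \DD^A \to \DD$ preserves colimits.
	If $Z = \colim_{a \in A} X_a$ with every $X_a$ dualizable, it follows that the internal hom
	\[
		\hom(Z,Y) \simeq \lim_{a \in A} (X_a^\vee \otimes Y) \qin \DD
	\]
	preserves colimits in $Y$.
	The canonical map $\hom(Z,\one_\DD) \otimes Y \to \hom(Z,Y)$ is invertible for $Y = \one_\DD$, which generates $\DD$ under colimits and shifts.
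	It is therefore invertible for all $Y$, and $Z$ is dualizable.
\end{proof}

In particular, by Theorem \ref{tate}, the functors $\Sym^k$ preserve dualizable objects in $\CC$ and in $\cMod_E$.

\section{Euler characteristics}\label{sec-euler}

In this section we define the Euler characteristic and show that it is positive for loop spaces.
Call an $E$-module \emph{finite} if it can be obtained from $E$ by finitely many shifts and cofibers.

\begin{prop}[{\cite[Proposition 10.11]{Mat}}]\label{finite}
	An object of $\cMod_E$ is dualizable if and only if it is finite.
\end{prop}

The cited result is phrased in terms of perfect modules, that is, retracts of finite ones, but this is the same condition.
Indeed, the homotopy groups of a perfect module $M$ are finitely generated over the regular local ring $\pi_0 E$, so they have finite projective dimension.
If they are projective, then $M$ is a finite sum of shifts of $E$.
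Otherwise, choose a map from such a sum to $M$ which is surjective on homotopy groups, and apply induction to its fiber, which has smaller projective dimension.

\begin{defn}
	Let $F$ be an algebraic closure of the fraction field of $\pi_0 E$.
	To a finite $E$-module $M$ we attach the finite-dimensional super vector space
	\[
		\Phi(M) := F \otimes_{\pi_0 E} (\pi_0 M \oplus \pi_1 M),
	\]
	and the \emph{Euler characteristic} $\chi(M) := \dim_F \Phi(M)_{\mathrm{even}} - \dim_F \Phi(M)_{\mathrm{odd}}$.
	For dualizable $X \in \CC$ we set $\chi(X) := \chi(E \otimes X)$.
\end{defn}

As $F$ is flat over $\pi_0 E$, the functor $\Phi$ takes cofiber sequences to six-term exact sequences.
The K\"unneth map
\[
	\Phi(M) \otimes_F \Phi(M') \too \Phi(M \otimes_E M')
\]
is invertible for $M = E$, and hence for all finite $M$ by the five lemma.
Thus $\Phi$ is symmetric monoidal, and $\chi$ is additive in cofiber sequences and multiplicative in tensor products.

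The \emph{dimension} $\dim(X)$ of a dualizable object is the composite $\one \to X \otimes X^\vee \to \one$ of the coevaluation and the evaluation.
It is preserved by symmetric monoidal functors.

\begin{lem}\label{unit}
	If $X \in \CC$ is dualizable and $\chi(X)$ is prime to $p$, then $\dim(X)$ is invertible.
\end{lem}

\begin{proof}
	The image of $\dim(X)$ under $\pi_0 \one \to \pi_0 E \subset F$ is the categorical dimension of the super vector space $\Phi(E \otimes X)$, which is $\chi(X)$.
	This integer is a unit of $\pi_0 E$, so $E \otimes \dim(X)$ is invertible.
	The functor $E \otimes -$ is conservative on $\CC$, by the K\"unneth isomorphism for $\Kn$ and the fact that $\Kn_* E \neq 0$.
\end{proof}

We now turn to loop spaces, beginning with the algebra.

\begin{lem}\label{hopf}
	Let $H$ be a finite-dimensional supercommutative Hopf superalgebra over $F$ whose augmentation ideal $J$ satisfies $J = J^2$.
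	Then the odd part of $H$ is zero.
\end{lem}

\begin{proof}
	The even part of $H$ is central and Artinian, and the odd part generates a nilpotent ideal.
	So $H$ is a finite product of local superalgebras, each with residue field $F$ and nilpotent maximal ideal.
	Let $g\colon H \to F$ be the residue map of one of the factors.
	The translation $(g \otimes \Id) \circ \Delta$ is an algebra automorphism of $H$ whose composite with the counit is $g$, so it carries $\ker(g)$ onto $J$.
	Hence the maximal ideal of this factor equals its own square, and being nilpotent, it vanishes.
	Thus $H$ is a product of copies of $F$.
\end{proof}

\begin{prop}\label{positive}
	Let $G$ be a $\pi$-finite loop space such that $E[G] \in \cMod_E$ is dualizable.
	Then $\chi(E[G]) > 0$.
\end{prop}

\begin{proof}
	Let $e$ be the product of the orders of the groups $\pi_k G$ for $k \geq 0$, and let $P\colon G \to G$ be the pointed map $x \mapsto x^e$.
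	It induces the $e$-th power map, which is trivial, on every $\pi_k G$.
	Therefore the self-map that $P$ induces on the Whitehead cover $\tau_{\geq k} G$ becomes null after composing with $\tau_{\geq k} G \to K(\pi_k G, k)$, and so lifts to $\tau_{\geq k+1} G$.
	It follows that the $r$-fold iterate of $P$ factors through $\tau_{\geq r} G$, and hence is null for large $r$.

	Since $E[-]$ and $\Phi$ are symmetric monoidal, the linear dual $H$ of $\Phi(E[G])$ is a finite-dimensional supercommutative Hopf superalgebra over $F$.
	Its product comes from the diagonal of $G$, and its coproduct from the multiplication of $G$.
	Let $J$ be its augmentation ideal.
	The map $P^*$ is the composite $H \to H^{\otimes e} \to H$ of the iterated coproduct and product.
	For $x \in J$ we have $\Delta(x) \equiv x \otimes 1 + 1 \otimes x$ modulo $J \otimes J$, and consequently
	\[
		P^*(x) \equiv e x \pmod{J^2}.
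	\]
	An iterate of $P^*$ vanishes on $J$, while $e$ is invertible in $F$, so $J = J^2$.
	By Lemma \ref{hopf}, $H$ is purely even, and thus $\chi(E[G]) = \dim_F H \geq 1$.
\end{proof}

\section{Symmetric powers}\label{sec-sym}

In this section we convert a non-zero Euler characteristic into one which is prime to $p$.
The symmetric powers of a finite $E$-module, formed in $\cMod_E$, are finite by Lemma \ref{formal} and Proposition \ref{finite}, so the following makes sense.

\begin{defn}
	For a finite $E$-module $M$, we let
	\[
		\sigma(M) := \sum_{k \geq 0} \chi(\Sym^k M)\, t^k = 1 + \chi(M)\, t + \cdots \qin \ZZ[[t]].
	\]
\end{defn}

\begin{lem}\label{macdonald}
	For every finite $E$-module $M$ we have $\sigma(M) = \sigma(E)^{\chi(M)}$.
\end{lem}

\begin{proof}
	Let $M' \to M \to M''$ be a cofiber sequence of finite modules.
	Regard $M' \to M$ as a filtration of $M$ whose associated graded is $M'$ in degree $0$ and $M''$ in degree $1$.
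	The underlying object and the associated graded are colimit preserving symmetric monoidal functors on filtered objects (with the Day convolution), so they commute with $\Sym^k$.
	Hence $\Sym^k M$ has a finite filtration with graded pieces
	\[
		\Sym^{k-j} M' \otimes_E \Sym^j M'', \qquad 0 \leq j \leq k.
	\]
	Taking Euler characteristics gives $\sigma(M) = \sigma(M')\sigma(M'')$.
	Thus both sides of the claimed formula are invertible power series which are multiplicative in cofiber sequences.
	They agree on $E$, and so on all finite modules.
\end{proof}

\begin{prop}\label{sylow}
	Let $M$ be a finite $E$-module with $\chi(M) > 0$, and let $N \geq 1$ be the largest power of $p$ dividing $\chi(M)$.
	Then $\chi(\Sym^N M)$ is prime to $p$.
\end{prop}

\begin{proof}
	Write $\chi(M) = Nu$, and let $s(t) := \sigma(E) = 1 + t + \cdots$.
	Since $N$ is a power of $p$,
	\[
		\sigma(M) = s(t)^{Nu} \equiv s(t^N)^u = 1 + u t^N + \cdots \pmod{p}.
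	\]
	Comparing coefficients of $t^N$, we get $\chi(\Sym^N M) \equiv u \not\equiv 0 \pmod p$.
\end{proof}

\begin{remark}
	As an illustration, take $p = 2$ and $n = 1$, where $\chi(E[\BB\Gamma])$ is the number of conjugacy classes of a finite $2$-group $\Gamma$.
	The module $M = E[\BB C_2]$ has Euler characteristic $2$, and $\Sym^2 M = E[\BB(C_2 \wr C_2)]$ has Euler characteristic $5$.
\end{remark}

\section{The inductive argument}

We now pass from $m$-semiadditivity to $(m{+}1)$-semiadditivity, first for $\SpKn$ and then for $\SpTn$.

\subsection*{Higher semiadditivity of $\SpKn$}

\begin{assum}\label{assum}
	For some fixed $m \geq 1$, the category $\CC$ is $m$-semiadditive.
\end{assum}

Let $B$ be a connected $(m{+}1)$-finite space, with a base point $i\colon \pt \to B$ and projection $q\colon B \to \pt$.
We give $\CC^B$ the pointwise tensor product, and let $V := i_! \one$, so that $i^* V \simeq \one[\Omega B]$.

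\begin{defn}
	A local system $W \in \CC^B$ is \emph{good} if
	\[
		\Nm_q\colon q_!(W \otimes X) \too q_*(W \otimes X) \qin \CC
	\]
	is an isomorphism for every $X \in \CC^B$.
\end{defn}

\begin{lem}\label{good}
	The local system $V$ is good.
	Good local systems are closed under retracts, under tensoring with arbitrary local systems, and under homotopy orbits by finite groups.
\end{lem}

\begin{proof}
	By (N3), the composite
	\[
		q_! i_! \xrightarrow{\ \Nm_q\ } q_* i_! \xrightarrow{\ \Nm_i\ } q_* i_*
	\]
	is the norm of the identity of the point, and so is invertible.
	The second map is invertible by (N1), since the fiber $\Omega B$ of $i$ is $m$-finite.
	Thus $\Nm_q$ is invertible on the image of $i_!$, and the projection formula $V \otimes X \simeq i_! i^* X$ shows that $V$ is good.

	Closure under retracts and tensoring is immediate from the definition.
	For the last claim, the functors $- \otimes X$ and $q_!$ preserve all colimits, and $q_*$ preserves homotopy orbits by finite groups by Theorem \ref{tate} and Lemma \ref{formal}(1).
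\end{proof}

\begin{thm}\label{main}
	For every $n \geq 0$, the category $\SpKn$ is $\infty$-semiadditive.
\end{thm}

\begin{proof}
	We prove $m$-semiadditivity by induction on $m$, starting from Theorem \ref{tate}.
	So we work under Assumption \ref{assum}, and by (N2) we have to show that the unit of $\CC^B$ is good for every $B$ as above.

	Suppose first that $n \geq 1$.
	The space $\Omega B$ is $m$-finite, so $\one[\Omega B]$ is dualizable by Lemma \ref{formal}(2), and hence so is $E[\Omega B]$.
	By Proposition \ref{positive} we have $\chi(E[\Omega B]) > 0$.
	Let $N$ be the largest power of $p$ dividing this number, and set
	\[
		W := \Sym^N V = (V^{\otimes N})_{h\Sigma_N} \qin \CC^B.
	\]
	By Lemma \ref{good}, $W$ is good.
	Its value $i^* W \simeq \Sym^N \one[\Omega B]$ is dualizable by Lemma \ref{formal}(2).
	As $E \otimes i^* W \simeq \Sym^N E[\Omega B]$, Proposition \ref{sylow} and Lemma \ref{unit} show that $\dim(i^* W)$ is invertible.

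	Dualizability of objects and invertibility of maps in $\CC^B$ are checked pointwise, and $B$ is connected.
	Therefore $W$ is dualizable, and the composite
	\[
		\dim(W)\colon \one \too W \otimes W^\vee \too \one \qin \CC^B
	\]
	is an isomorphism.
	The unit is thus a retract of $W \otimes W^\vee$, so it is good by Lemma \ref{good}.

	For $n = 0$, where $\CC$ is the category of rational spectra, Theorem \ref{tate} and Lemmas \ref{formal}(1) and \ref{good} hold unchanged.
	Here $i^* V \simeq \QQ[\pi_1 B]$ already has invertible dimension $|\pi_1 B|$, and the previous paragraph applies with $W = V$.
\end{proof}

\subsection*{Higher semiadditivity of $\SpTn$}

The main theorem of \cite{CSY} follows with little extra work.

\begin{thm}\label{telescopic}
	For every $n \geq 0$, the category $\SpTn$ is $\infty$-semiadditive.
\end{thm}

\begin{proof}
	We may assume $n \geq 1$, as the two localizations agree at height $0$.
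	Repeat the proof with $\CC = \SpTn$, keeping $\cMod_E$ as before, and reading $E \otimes -$ as the colimit preserving symmetric monoidal functor
	\[
		\SpTn \xrightarrow{\ L_{\Kn}\ } \SpKn \too \cMod_E.
	\]
	Theorem \ref{tate} holds for $\SpTn$ by Kuhn \cite{Kuhn} (see also \cite{CM}).
	The only other point to revisit is the use of conservativity in Lemma \ref{unit}.
	Passing to the cofiber of $\dim(X)$, it is enough to show that a dualizable $Z \in \SpTn$ with $L_{\Kn} Z = 0$ is zero.

	The $\Tn$-local ring spectrum $R := \hom(Z,Z) \simeq Z^\vee \otimes Z$ is $\Kn$-acyclic.
	Choose the telescope $\Tn$ to be a ring spectrum, and recall that it is $\KK(j)$-acyclic for $j \neq n$.
	The smash product $\Tn \wedge R$ is then a $p$-local ring spectrum which is $\KK(j)$-acyclic for all $0 \leq j \leq \infty$, and such a ring spectrum vanishes by the nilpotence theorem \cite[Theorem 3]{HSm}.
	Hence $R = 0$, and so $Z = 0$.
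\end{proof}

\begin{remark}
	By \cite[Corollary 3.3.2(2)]{CSY}, $\infty$-semiadditivity passes from $\SpTn$ to modules over any commutative algebra in it.
	Theorem \ref{telescopic} therefore also contains the result of \cite{BM} on modules over $L_{\mathrm{T}(n+1)}\KK(\mathbb{S}_{\Kn})$.
\end{remark}

\end{document}
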